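# The failure of the vanishing viscosity limit in a strictly hyperbolic system with a convex entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we show that the vanishing viscosity method need not select a solution of a system of conservation laws in one space dimension. We construct a smooth, strictly hyperbolic $3\times3$ system with a strictly convex entropy, and Riemann data, for which the viscous solutions are uniformly bounded but do not converge, not even as distributions. We determine all their limit points. These form a circle of distinct entropy solutions, none of which is self-similar and all of which have infinite total variation. The cause lies inside one viscous shock layer. The layer has a slow manifold on which the flow is Hamiltonian at leading order, and the displacement of this manifold produces a nonlinear friction. This mechanism was identified by Jaibi, Doelman, Chirilus-Bruckner and Meron in a vegetation model. By Melnikov's method we tune the friction so that the layer switches forever between two states, at geometrically growing times.

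## 1 Introduction

Systems of conservation laws $\mathbf u_t+f(\mathbf u)_x=0$ describe gases, elastic solids and many other media in which dissipation is negligible. Their solutions develop shocks, after which the equations alone no longer determine the evolution. The classical remedy, advocated by Gelfand [14], is to restore a small viscosity,
$$\mathbf u_t+f(\mathbf u)_x=\nu\,\mathbf u_{xx},\tag{1.1}$$
and to take the limit $\nu\downarrow0$ as the relevant solution. Whether this limit exists for large data is a basic question of the field; see [4, 10] for surveys.

The answer is positive in several settings. Kruzhkov [22] proved convergence for scalar equations. Bianchini and Bressan [3] proved it for all strictly hyperbolic systems and data of small total variation. Convergence is also known near piecewise smooth solutions whose shocks are weak [15] or have stable viscous profiles [23]. For large data in certain $2\times2$ systems, DiPerna's theory [12] gives convergent subsequences, but does not say whether their limits agree.

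The known negative results are of a different kind. Without a convex entropy, solutions of strictly hyperbolic systems may blow up [19] or concentrate [20]. Where strict hyperbolicity fails, a Riemann problem may have several solutions whose shocks have viscous profiles [1]. Convex integration yields non-unique weak solutions [6], but does not obtain them as viscous limits. Vanishing diffusion may fail to select a solution of the linear transport equation in two dimensions, if the prescribed velocity field is rough [9]. To our knowledge it has remained open whether bounded solutions of (1.1), with fixed data, can have more than one limit point when the system is strictly hyperbolic and has a convex entropy.

In this paper we show that they can. We take $\mathbf u\in\mathbb R^3$ and a gradient flux $f=\nabla\Phi$, so that $\frac12|\mathbf u|^2$ is an entropy that is dissipated by the viscosity. The data consist of a single jump,
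$$\mathbf u(x,0)=(-2K\operatorname{sgn}x,\,0,\,0).\tag{1.2}$$
We construct $\Phi\in C^\infty(\mathbb R^3)$ such that all solutions $\mathbf u^\nu$ take their values in one bounded convex set on which the system is strictly hyperbolic. Their limit points as $\nu\downarrow0$ form a circle of explicit entropy solutions (Theorem 3.3). Moreover, their total variation tends to infinity at every positive time (Corollary 3.4).

The driving mechanism is taken from the study of vegetation fronts by Jaibi, Doelman, Chirilus-Bruckner and Meron [18]. They observed that the $O(\varepsilon)$ displacement of a slow manifold turns an integrable reduced flow into an oscillator with nonlinear friction. The friction can be varied while the reduced flow is kept frozen, and Melnikov integrals decide which orbits persist. In [18] this takes place in a traveling wave equation, where a spiraling orbit yields countably many fronts. Here it takes place in time, inside a shock layer, and the turns of a spiraling orbit yield countably many waves that leave the shock.

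Other ingredients also have a history. A Burgers shock that carries a transverse $2\times2$ system appears in [19]. It appears with a convex entropy in [2], where oscillatory instabilities of the profile were found numerically. Designing a nonlinearity so as to prescribe a reduced flow goes back to Poláčik (see [11]), and was carried out for fronts in [7]. Slow exchange of mass between potential wells is due to Kramers [21]. That time averages fail to converge near an attracting heteroclinic cycle is Bowen's example [13, 24].

The paper is organized as follows. Section 2 is preparatory. We treat the Burgers shock in section 2.1 and the transverse fields in section 2.2, define the flux in section 2.3, and derive the slow flow in section 2.4. In section 3 we follow the Riemann problem onto the slow manifold (section 3.1), construct the heteroclinic cycle (section 3.2) and pass to the limit (section 3.3). Section 4 is a discussion.

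**Remark 1.1.** The constants of the construction are chosen in the order
$$P_0,\quad\varepsilon,\quad\mu,\quad t_0,\quad K,\quad\gamma,\quad\rho .$$
The number $P_0$ is provided by Theorem 3.2. Each later constant is taken small (large in the case of $K$) in terms of its predecessors. All estimates are uniform in two further parameters $(\alpha,\kappa)$, which lie in the disc $D=\{(\alpha-\frac15)^2+\kappa^2\le\frac1{100}\}$ and are fixed last. The symbol $C$ denotes constants independent of $\mu,t_0,K,\gamma,\rho$, while $C_\mu$ may depend on $\mu$.

## 2 Set-up of the problem

The data (1.2) are scale invariant, so $\mathbf u^\nu(x,t)=\mathbf u^1(x/\nu,t/\nu)$. We therefore set $\nu=1$ and study large times. Write $\mathbf u=(u,\rho w)$ with $w=(w_1,w_2)$, and take
$$\Phi(u,\rho w)=\tfrac16u^3+\rho^2\hat\Psi(u,w).\tag{2.1}$$
Then (1.1) becomes
$$u_t+\big(\tfrac12u^2+\rho^2\hat\Psi_u(u,w)\big)_x=u_{xx},\qquad w_t+\big(\nabla_w\hat\Psi(u,w)\big)_x=w_{xx},\tag{2.2}$$
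which also makes sense for $\rho=0$.

We use the following standard theorem twice; see [17, §6.1] and [5, 8]. The $C^1$ norm of a map is the supremum of the map and of its derivative.

**Lemma 2.1.** *Let $\mathcal A\le-\omega<0$ be self-adjoint on a Hilbert space $X_0$, and let $X_1$ be its form domain, with norm $\|(1-\mathcal A)^{1/2}\cdot\|$. There are $\delta_0,C_0>0$, depending only on $\omega$, with the following property. If $Y:\mathbb R^n\times X_1\to\mathbb R^n$ and $Z:\mathbb R^n\times X_1\to X_0$ have $C^1$ norms at most $\delta_0$, then*
$$\dot p=Y(p,z),\qquad\dot z=\mathcal Az+Z(p,z)$$
*has an invariant $C^1$ graph $z=\Sigma(p)$ with $\|\Sigma\|_{C^1}\le C_0\|Z\|_{C^1}$. In the supremum norms, $\Sigma$ depends continuously on $(Y,Z)$. Every solution stays within distance $C_0e^{-\omega t/2}\|z(0)-\Sigma(p(0))\|_{X_1}$ of a solution on the graph, for all $t\ge0$.*

If the bounds hold only on a ball, we first multiply $Y$ and $Z$ by a fixed cut-off function. The conclusions then apply to solutions that stay where the cut-off equals one.

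### 2.1 The fast problem

For a positive weight $m(x)$ we put
$$\mathcal L_mv=v_{xx}-\Big(\frac{m'}{m}v\Big)_x=\Big(m\Big(\frac vm\Big)_x\Big)_x,\qquad\|v\|_0^2=\int\frac{v^2}{m},\qquad\|v\|_1^2=\|v\|_0^2+\int m\Big(\frac vm\Big)_x^2 .$$
The operator $\mathcal L_m$ is self-adjoint and nonpositive for $\|\cdot\|_0$, and $\|\cdot\|_1$ is its form norm.

For $\rho=0$ the first equation of (2.2) is Burgers' equation. It has the standing shock $U(x)=-2K\tanh Kx$, with linearization $\mathcal L_{m_0}$, where $m_0=\operatorname{sech}^2Kx$. This operator is conjugate to $\partial_x^2-K^2+2K^2\operatorname{sech}^2Kx$. Hence $\mathcal L_{m_0}\le-K^2$ on functions of integral zero.

Let $u^0$ be the solution of Burgers' equation with data $-2K\operatorname{sgn}x$. For $K=1$ the Cole–Hopf formula gives
$$u^0=U+\frac{2h_x}{1-h},\qquad h=\tfrac12e^{-t}\operatorname{sech}x\;\,e^{t\partial_x^2}e^{-|x|}.$$
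Here $0<h\le\frac12$, and $h$ is even and decreasing in $|x|$. By rescaling and the maximum principle, $u^0$ has the sign of $U$ for every $K$, and
$$|U|\le|u^0|\le2K,\qquad\|u^0(t)-U\|_1\le CK^Ce^{-K^2t}\quad(t\ge K^{-2}).\tag{2.3}$$
Thus the layer forms almost instantly when $K$ is large. From then on, the value of $u$ serves as a spatial coordinate.

### 2.2 The slow modes

We now design the linear transport of $w_1$ and $w_2$ inside the layer. Fix a smooth function $A$ with $A'=-1$ for $x\le1$ and $A'=1$ for $x\ge2$. Let $Z_i=[2i+1,2i+2]$ for $i=1,\dots,5$, and set
$$m_1=b_1e^{-A},\qquad m_2=b_2e^{A},\qquad a_j=m_j'/m_j,$$
where $b_1,b_2$ take the following values.

| | $(-\infty,4]$ | $Z_2$ | $Z_3$ | $Z_4$ | $[11,\infty)$ |
|---|---|---|---|---|---|
| $b_1$ | $1$ | $\mu^{3/2}$ | $1$ | $k\mu$ | $1$ |
| $b_2$ | $\mu^{3/2}$ | $1$ | $\mu^{3/2}$ | $\mu^{3/2}$ | $\mu^{3/2}$ |

On the four remaining intervals we interpolate $\log b_j$ with one fixed smooth step function that is strictly monotone inside the interval. The constant $k>0$ is specified in (2.6).

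The field $w_1$ has *wells* $1,3,5$, at $Z_1,Z_3,Z_5$, separated by *barriers* $2$ and $4$. The field $w_2$ has one well, number $2$, which is separated from $-\infty$ by barrier $1$ and from $+\infty$ by barrier $3$. Below, $m$ denotes the weight of the field to which a well or barrier belongs. We write $\mathcal L=(\mathcal L_{m_1},\mathcal L_{m_2})$ and use the corresponding norms for $w$.

Let $\vartheta_i\ge0$ be smooth, supported in the interior of $Z_i$, with integral one. For the four barriers we define
$$\omega_1=1-\int_{-\infty}^x\vartheta_2,\quad\omega_2=\int_{-\infty}^x(\vartheta_1-\vartheta_3),\quad\omega_3=\int_{-\infty}^x\vartheta_2,\quad\omega_4=\int_{-\infty}^x(\vartheta_3-\vartheta_5),$$
$$\mathcal R_i=\int_{\mathbb R}\frac{\omega_i}{m},\qquad\eta_i(x)=\frac1{\mathcal R_i}\int_{-\infty}^x\frac{\omega_i}{m}.$$
The function $\eta_i$ rises from $0$ to $1$ across barrier $i$. As $\mu\downarrow0$, dominated convergence gives
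$$\mathcal R_1,\mathcal R_2,\mathcal R_3\asymp\mu^{-3/2},\qquad\mu\mathcal R_4\to k^{-1}\int_{Z_4}e^A .$$
For the wells $i\in\{1,2,3,5\}$ we put $\chi_i=\eta_{i-1}-\eta_{i+1}$, with $\eta_0=1$ and $\eta_6=0$. We regard $e_i=m\chi_i$ as a vector function whose other component is zero. Then
$$\mathcal Le_i=\frac{\omega_{i-1}'}{\mathcal R_{i-1}}-\frac{\omega_{i+1}'}{\mathcal R_{i+1}},\tag{2.4}$$
where terms with index $0$ or $6$ are absent. The right side is supported in the wells, so $\|\mathcal Le_i\|_0\le C\mu$.

On $Z_i$ we have $\chi_i=1+O(\mu)$ in $C^1$, while the other $\chi_j$ of the same field are $O(\mu)$ there. Moreover $\langle e_i,e_j\rangle_0\to M_i\delta_{ij}$, where
$$M_1=\int_{-\infty}^4e^{-A},\quad M_2=\int_{Z_2}e^{A},\quad M_3=\int_{Z_3}e^{-A},\quad M_5=\int_{11}^\infty e^{-A}.\tag{2.5}$$
We set $\beta=M_5/M_3$ and choose $k$ such that
$$\lim_{\mu\downarrow0}\frac{1+\beta}{M_5\,\mu\mathcal R_4}=\frac1\varepsilon .\tag{2.6}$$

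**Lemma 2.2.** *There is $\omega>0$ such that, for small $\mu$, the spectrum of $\mathcal L$ consists of four eigenvalues in $[-C\mu,0]$, counted with multiplicity, and a subset of $(-\infty,-\omega]$. The spectral projection $\Pi$ of the four eigenvalues satisfies $\|(1-\Pi)e_i\|_1\le C\mu$.*

**Proof.** Write $y=w/m$ in each field, and suppose that $y$ vanishes at the midpoint $x_i$ of $Z_i$ for each of the four wells. We claim that $\int my^2\le C\int my_x^2$.

For the first field, cut the line at the midpoints of $Z_2$ and $Z_4$. For the second, cut it at $4$ and $7$. On each piece that contains a well, $b_j$ does not increase as one moves away from $x_i$. On a bounded part of such a piece we therefore have
$$m(x)y(x)^2\le C\Big|\int_{x_i}^xmy_x^2\Big|.$$
On the two tails of the first field, use Hardy's inequality $\int_a^\infty e^{-x}y^2\le4\int_a^\infty e^{-x}y_x^2$, valid if $y(a)=0$, and its reflection. On the two outer pieces of the second field, $b_2$ is constant. There, use $\int_a^\infty e^xy^2\le4\int_a^\infty e^xy_x^2$, valid if the left side is finite, and its reflection. This proves the claim.

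By the min–max principle, the spectral subspace of $(-\omega,0]$ has dimension at most four, for some $\omega>0$ independent of $\mu$. On the four-dimensional span of the $e_i$ we have $\|\mathcal Le\|_0\le C\mu\|e\|_0$. This gives four eigenvalues in $[-C\mu,0]$. Finally, $\|(1-\Pi)e_i\|_1\le C\|\mathcal Le_i\|_0$ by the spectral theorem. $\square$

### 2.3 The flux and its characteristic speeds

Next we let the content of wells $1,2,3$ drive a current of the other field across barriers $1,2,3$. Put
$$g(R)=\tfrac13R^3-\alpha R,$$
and let $J_1,J_2,J_3$ be smooth, compactly supported functions. They are obtained by multiplying the following expressions by a fixed cut-off that equals one on $[-20,20]$:
$$J_1(-Q)=Q^3-Q+g(Q)+\varepsilon\kappa,\qquad J_2(p)=p+P_0,\qquad J_3(p)=g\big((1+\beta)p\big).\tag{2.7}$$
Let $\tau\in C_c^\infty(\mathbb R)$ satisfy $\tau(s)=s$ for $|s|\le1$, and define
$$\Theta(x,w)=\frac{\vartheta_1}{\eta_1'}\,\tau(w_2)J_1(M_1e^Aw_1)+\frac{\vartheta_2}{\eta_2'}\,\tau(w_1)J_2(M_2e^{-A}w_2)+\frac{\vartheta_3}{\eta_3'}\,\tau(w_2)J_3(M_3e^Aw_1).$$
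Since $1/\eta_i'=\mu^{3/2}\mathcal R_ie^{\pm A}$ on $Z_i$, each derivative of $\Theta$ is bounded uniformly in $\mu$.

Let $\vartheta_0$ be smooth, positive on $(1,13)$ and zero elsewhere. Let $\varsigma$ be smooth and supported in $[-3,3]$, with $\varsigma(u)=u$ for $|u|\le2$. We define
$$\begin{aligned}\Psi(x,w)&=\tfrac12\big(a_1w_1^2+a_2w_2^2\big)+\mu\Theta(x,w)+\gamma\vartheta_0w_1w_2,\\ \hat\Psi(u,w)&=\Psi\big(U^{-1}(u),w\big)+\gamma\varsigma(u)(w_1+w_2).\end{aligned}\tag{2.8}$$
The function $\Psi$ is independent of $x$ for $x\le1$ and for $x\ge13$. Hence $\Psi(U^{-1}(u),w)$ extends smoothly to all $u\in\mathbb R$, independently of $u$ beyond $\pm2K$. Near the two end states the system is uncoupled:
$$\hat\Psi=\tfrac12(w_1^2-w_2^2)\ \text{ for }u\ge3,\qquad\hat\Psi=\tfrac12(w_2^2-w_1^2)\ \text{ for }u\le U(13).\tag{2.9}$$
The terms with $\gamma$ serve only to separate the characteristic speeds.

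**Lemma 2.3.** *Fix a small $\mu$ and any $R_0>0$. If $K$ is large, then $\gamma>0$ small, and then $\rho>0$ small, the matrix $D^2\Phi$ has three distinct eigenvalues for $|u|\le2K+1$, $|w|\le R_0$.*

**Proof.** For $|u|\le2$,
$$D^2\Phi=\begin{pmatrix}u&\rho\gamma&\rho\gamma\\ \rho\gamma&1&0\\ \rho\gamma&0&-1\end{pmatrix}.$$
Since $\rho\gamma\neq0$, its eigenvalues strictly interlace with $\pm1$.

For $|u|\ge2$, the matrix tends to $\operatorname{diag}(u,D_w^2\hat\Psi)$ as $\rho\to0$. By compactness it suffices to show that this limit has simple eigenvalues. If $u\ge U(1)$ or $u\le U(13)$, they are $u$ and $\pm1$. Otherwise $u=U(x)$ with $1<x<13$, and $|u|\ge K$ exceeds $\|D_w^2\Psi\|$. It remains to consider $D_w^2\Psi$. On $Z_1\cup Z_2\cup Z_3$ it equals $\operatorname{diag}(-1,1)+O(\mu+\gamma)$. Elsewhere in $(1,13)$ it is symmetric with off-diagonal entry $\gamma\vartheta_0>0$. In both cases its eigenvalues are distinct. $\square$

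### 2.4 The slow flow of the full system

Put $u=U+\sigma\phi$ with $\sigma=e^{-K^2t_0/2}$. Then (2.2) reads
$$\phi_t=\mathcal L_{m_0}\phi-\partial_xE_0,\qquad w_t=\mathcal Lw-\partial_x(N+E),\tag{2.10}$$
where
$$N=\mu\nabla_w\Theta(x,w),\qquad E_0=\tfrac12\sigma\phi^2+\sigma^{-1}\rho^2\hat\Psi_u,\qquad E=\nabla_w\hat\Psi(U+\sigma\phi,w)-(a_1w_1,a_2w_2)-N .$$
We work in the invariant subspace $\int\phi=\int w_1=0$, with the norm $\|\cdot\|_1$.

The term $N$ is supported in $Z_1\cup Z_2\cup Z_3$. There $m\ge\mu^{3/2}/C$ and $\|w\|_{H^1(Z_i)}\le C\|w\|_1$. Hence
$$\|N\|_0+\|\partial_xN\|_0\le C\mu^{1/4}(1+\|w\|_1)\qquad\text{for all }w.\tag{2.11}$$
For the same reason, the derivatives of $N$ and $\partial_xN$ with respect to $w$ are $O(\mu^{1/4})$ on any fixed ball.

The terms $E_0$ and $E$ are negligible. Fix $\mu$, $t_0$ and a ball. For large $K$, the term $E$ vanishes outside $[-14,14]$. On that interval the norms of $w$ are equivalent to the $L^2$ and $H^1$ norms, with constants $C_\mu$. The derivatives of $\hat\Psi$ in $u$ cost at most a factor $C_\mu e^{CK}$, and $\sigma e^{CK}\to0$ as $K\to\infty$. Choosing $K$, $\gamma$ and $\rho$ in this order, we obtain
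$$\partial_xE_0,\ E,\ \partial_xE\quad\text{have $C^1$ norm at most }\mu^2\text{ on the ball},\tag{2.12}$$
as maps from $\|\cdot\|_1$ to $\|\cdot\|_0$. The function $\nabla_w\Psi$ and its $x$-derivatives are globally Lipschitz in $w$. So for $\gamma=0$ and $\|\phi\|_1\le1$ we also have
$$\|\partial_xE\|_0\le\mu^2(1+\|w\|_1)\qquad\text{for all }w.\tag{2.13}$$

As slow coordinates we use the masses $p_i=\langle w,\Pi e_i\rangle_0$. The sum $e_1+e_3+e_5=(m_1,0)$ lies in the kernel of $\mathcal L$, so $p_1+p_3+p_5=\int w_1=0$. Three coordinates remain, which we take to be
$$Q=-p_1,\qquad P=p_2+P_0,\qquad R=(1+\beta)p_3 .$$

**Theorem 2.4.** *For small $\mu$, system (2.10) has a locally invariant $C^1$ manifold $\mathcal M_\mu$, parametrized by $|Q|,|P|,|R|\le10$ and attracting in the sense of Lemma 2.1. In the slow time $s=\mu t$, the flow on $\mathcal M_\mu$ is*
$$\dot Q=P,\qquad\dot P=Q^3-Q+\varepsilon\kappa+g(Q)-g(R),\qquad\dot R=\frac{Q-R}{\varepsilon}+(1+\beta)P,\tag{2.14}$$
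*up to an error that depends continuously on $(\alpha,\kappa)$ and tends to zero in $C^1$ as $\mu\downarrow0$. A steady state on $\mathcal M_\mu$ satisfies*
$$w_2(x)=J\operatorname{sgn}x\quad\text{for }|x|\ge14,\qquad\text{with }J=\mu\big(g(R)+o(1)\big).\tag{2.15}$$

**Proof.** Let $z=(\phi,(1-\Pi)w)$. By section 2.1 and Lemma 2.2, the linear part of the equation for $z$ is self-adjoint, with a spectral gap independent of $\mu$ and $K$. By (2.11) and (2.12), all other terms in the equations for $p$ and $z$ are $O(\mu^{1/4})$ in $C^1$ on a fixed ball. Lemma 2.1 gives a graph $z=\Sigma(p)$ of size $O(\mu^{1/4})$ in $C^1$. On this graph, Lemma 2.2 and (2.5) give
$$w=\sum_i\frac{p_i}{M_i}e_i+o(1)\qquad\text{in }\|\cdot\|_1,\tag{2.16}$$
and the same expansion holds for $\Pi w$. Here and below, all errors are uniform together with their first derivatives in $p$.

Integration by parts yields
$$\frac{dp_i}{dt}=\langle\Pi w,\mathcal Le_i\rangle_0+\int(N+E)\cdot\Big(\frac{\Pi e_i}{m}\Big)_x .$$
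Replacing $\Pi e_i$ by $e_i$ in the integral costs at most $\|N+E\|_0\|(1-\Pi)e_i\|_1=O(\mu^{5/4})$. Dropping $E$ costs $O(\mu^2)$. By (2.4), therefore,
$$\frac{dp_i}{dt}=\mathcal J_{i-1}-\mathcal J_{i+1}+o(\mu),\qquad\mathcal J_i=\frac1{\mathcal R_i}\int\omega_i'\,\frac{\Pi w}{m}+\int N\eta_i' .$$
In $\mathcal J_i$ we take the components in the field of barrier $i$, and $\mathcal J_0=\mathcal J_6=0$.

The first term of $\mathcal J_i$ is $O(\mu^{3/2})$ for $i\le3$. For $i=4$ it equals $\mathcal R_4^{-1}(p_3/M_3-p_5/M_5+o(1))$.

For the second term, consider $Z_i$ with $i\le3$. The field that has a barrier there is $O(\mu^{3/4})$ in $H^1(Z_i)$, so $\tau$ acts as the identity. By (2.16), the argument of $J_i$ is $p_i+o(1)$ in $H^1(Z_i)$. On $Z_i$, the component of $N$ in the field of the barrier is thus $\mu(\vartheta_i/\eta_i')(J_i(p_i)+o(1))$, and the other component is $O(\mu^{7/4})$. It follows that
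$$\mathcal J_i=\mu J_i(p_i)+o(\mu)\quad(i=1,2,3),\qquad\mathcal J_4=\frac{R-Q}{M_5\mathcal R_4}+o(\mu).$$
Inserting (2.6) and (2.7) gives (2.14).

In a steady state, the total flux $-m_2(w_2/m_2)_x+N_2+E_2$ of the second field is a constant $J$. Multiplying by $\eta_3'$ and integrating gives $J=\mu J_3(p_3)+o(\mu)$, as above. For $x\ge14$ we have $w_2-\partial_xw_2=J$, and the solution $e^x$ of the homogeneous equation has infinite norm. Hence $w_2=J$ there. Likewise $w_2=-J$ for $x\le-14$. $\square$

System (2.14) is itself singularly perturbed, with critical manifold $\{R=Q\}$. On this manifold $g$ cancels, and the reduced flow is the integrable equation $\ddot Q=Q^3-Q$, whatever the value of $\alpha$. As in [18], $g$ returns at the next order as a friction term, through the displacement of the slow manifold.

**Corollary 2.5.** *For small $\varepsilon$, and then small $\mu$, the manifold $\mathcal M_\mu$ contains a locally invariant surface $\mathcal M_\varepsilon$ over $|Q|,|P|\le3$, attracting in the sense of Lemma 2.1. It is given by $R=Q+\varepsilon\beta P+O(\varepsilon^2)$, and the flow on it is*
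$$\dot Q=P+O(\varepsilon^2),\qquad\dot P=Q^3-Q+\varepsilon\big[\kappa-\beta(Q^2-\alpha)P\big]+O(\varepsilon^2).\tag{2.17}$$
*The remainders depend continuously on $(\alpha,\kappa)$. They are bounded by $C_1\varepsilon^2$ in $C^1$, where $C_1$ depends only on $\beta$.*

**Proof.** Take $\mu$ so small that the error in Theorem 2.4 is at most $\varepsilon^2$, and put $S=R-Q-\varepsilon\beta P$. Then
$$\dot S=-S/\varepsilon-\varepsilon\beta\dot P+O(\varepsilon^2).$$
In the time $s/\varepsilon$, Lemma 2.1 applies with $\mathcal A=-1$, $Y=O(\varepsilon)$ and $Z=O(\varepsilon^2)$. It gives a graph $S=O(\varepsilon^2)$ in $C^1$. On this graph, $g(Q)-g(R)=-\varepsilon\beta g'(Q)P+O(\varepsilon^2)$. $\square$

## 3 The viscous Riemann problem

We now follow the solution of (2.2) with data $u=-2K\operatorname{sgn}x$, $w=0$. Solutions are understood as mild solutions that are bounded on finite time intervals. Such solutions are unique, and smooth for $t>0$.

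### 3.1 Touching down near the slow manifold

**Lemma 3.1.** *With the constants chosen as in Remark 1.1, the solution exists on $[0,1]$. It satisfies $\int\phi=\int w_1=0$ and*
$$\|\phi(1)\|_1+\|w(1)\|_1\le C\mu^{1/4}.$$
*For $0\le t\le1$ we have $|w|\le C_\mu$ and $|u|\le2K+\frac12$. Moreover, $u$ lies in the regions (2.9) for $|x|\ge14$.*

**Proof.** First let $\gamma=\rho=0$, so that $u=u^0$. By (2.3), the flux of $w$ is bounded by $C_\mu(|w|+\mathbf 1_{[0,13]}(x))$, uniformly in $K$. Duhamel's formula for the heat equation gives
$$\sup_xe^{2|x|}|w(x,t)|\le C_\mu\sqrt t\qquad(0\le t\le1).$$
We may thus fix $t_0\le\frac12$, independently of $K$, such that $\|w(t_0)\|_0\le\mu$.

For large $K$, (2.3) and the choice of $\sigma$ give $\|\phi(t)\|_1\le\mu$ on $[t_0,1]$. Now use Duhamel's formula for $\mathcal L$, together with (2.11) and (2.13):
$$\|w(t)\|_1\le\frac{C\mu}{\sqrt{t-t_0}}+C\mu^{1/4}\int_{t_0}^t\frac{1+\|w(t')\|_1}{\sqrt{t-t'}}\,dt' .$$
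The singular Gronwall lemma [17, §7.1] gives $\|w(1)\|_1\le C\mu^{1/4}$. The remaining claims follow from (2.3), with a strict margin.

Now fix $K$ and let $(\gamma,\rho)$ vary. The function $u^0+2K\operatorname{sgn}x$ has Gaussian decay, and both $\hat\Psi_u$ and $\nabla_w\hat\Psi(u,0)$ vanish near $u=\pm2K$. The usual contraction argument for $(u-u^0,w)$ can therefore be carried out in the norm
$$\sup_{x,\;0<t\le1}e^{(K+2)|x|}\big(|v|+\sqrt t\,|v_x|\big).$$
It shows that the solution depends continuously on $(\gamma,\rho)$ in this norm, which controls $\|\cdot\|_1$ at $t=1$. So the estimates persist for small $\gamma$ and $\rho$.

Finally, $\int\phi$ and $\int w_1$ vanish initially. They are conserved because the corresponding fluxes agree at $\pm\infty$. $\square$

At time $1$ the solution is therefore close to the point $(Q,P,R)=(0,P_0,0)$ of $\mathcal M_\mu$.

### 3.2 A heteroclinic cycle created by the perturbed integrable flow

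For $\varepsilon=0$, system (2.17) has the Hamiltonian $H=\frac12P^2+\frac12Q^2-\frac14Q^4$. Its saddles $(\pm1,0)$ are joined by the two arcs $P=\pm(1-Q^2)/\sqrt2$. The value $\alpha=\frac15$ below is the classical one for this oscillator [16, §7.3]. We give a proof because our remainders are only $C^1$ and have no symmetry.

**Theorem 3.2.** *There are $P_0\in(0,1/\sqrt2)$ and $r_0>0$ such that the following holds for small $\varepsilon$ and for any remainders as in Corollary 2.5. For some $(\alpha,\kappa)\in D$, system (2.17) has saddles $S_\pm=(\pm1,0)+O(\varepsilon)$ that are joined by a heteroclinic cycle $\Gamma$. Every orbit that starts within distance $r_0$ of $(0,P_0)$ spirals towards $\Gamma$ from the inside.*

*Let $T_n$ be the successive times at which such an orbit crosses $Q=0$, numbered so that $Q>0$ on $(T_{2n},T_{2n+1})$. Then*
$$\frac{T_{2n+1}}{T_{2n}}\to\Lambda_1,\qquad\frac{T_{2n+2}}{T_{2n}}\to\Lambda,\qquad\text{where }1<\Lambda_1<\Lambda.\tag{3.1}$$
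*Given a neighborhood of $S_+$, the orbit lies in it during all but a bounded part of each interval $(T_{2n},T_{2n+1})$. The same holds for $S_-$ and the intervals $(T_{2n+1},T_{2n+2})$.*

**Proof.** Write the vector field as $X=(P+\varepsilon X_1,\;Q^3-Q+\varepsilon X_2)$. Along any orbit,
$$dH=\varepsilon\,(X_2\,dQ-X_1\,dP).\tag{3.2}$$

*Existence of the cycle.* The saddles persist, and $H(S_\pm)=\frac14+O(\varepsilon^2)$. Their separatrices, followed up to $Q=0$, depend continuously on $(\alpha,\kappa)$. They converge in $C^1$ to the unperturbed arcs as $\varepsilon\to0$.

Let $\Delta_+$ be the value of $H$ at which the unstable separatrix meets the half-line $\{Q=0,\ P>0\}$, minus the value for the stable separatrix. Define $\Delta_-$ likewise on $\{Q=0,\ P<0\}$. We have $\int_{-1}^1(Q^2-\alpha)(1-Q^2)\,dQ=\frac43(\frac15-\alpha)$. Hence (3.2) gives
$$\frac{\Delta_\pm}{\varepsilon}=\pm2\kappa+\frac{2\sqrt2}{3}\,\beta\Big(\alpha-\frac15\Big)+o(1),$$
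uniformly on $D$. The leading part is an invertible affine map that vanishes at the center of $D$. By Brouwer's theorem, $\Delta_+=\Delta_-=0$ at some point of $D$. This gives $\Gamma$.

*Attraction.* Parametrize the half-line $\{Q=0,\ P>0\}$ inside $\Gamma$ by the flux $\ell$ of $X$ through the segment between the given point and $\Gamma$. By (3.2), $H$ changes by $O(\varepsilon)$ during one turn. So the return map $\mathcal P$ is defined for $0<\ell\le\ell_0$, with $\ell_0$ independent of $\varepsilon$, and $\mathcal P(0+)=0$. Liouville's formula gives
$$\mathcal P'(\ell)=\exp\int\operatorname{div}X\,ds,\qquad\operatorname{div}X=-\varepsilon\beta(Q^2-\alpha)+O(\varepsilon^2).$$
Since $\alpha\le0.3$, the divergence is at most $\varepsilon\beta$ everywhere, and at most $-\varepsilon\beta/2$ where $|Q|\ge0.95$.

The time spent in $|Q|\le0.95$ during one turn is bounded, whereas the duration of the turn tends to infinity as $(\ell,\varepsilon)\to0$. After decreasing $\ell_0$, again independently of $\varepsilon$, we obtain $\mathcal P'\le e^{-\varepsilon}$. Hence $\mathcal P(\ell)\le e^{-\varepsilon}\ell$. Let $(0,P_0)$ be the point with $\ell=\ell_0/2$ for $\varepsilon=0$, and take $r_0$ small.

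*Passage times.* The last assertion of the theorem follows from the convergence to $\Gamma$. Let $-\lambda_\pm^s<0<\lambda_\pm^u$ be the eigenvalues at $S_\pm$. The divergence is negative there, so $\lambda^s_\pm>\lambda^u_\pm$.

Let $d_n$ be the distance of the orbit to $\Gamma$ at time $T_n$, and put $\tau_n=T_{n+1}-T_n$. Near a saddle, write the local invariant manifolds as $C^1$ graphs over the eigenspaces. The deviation from the stable manifold has logarithmic derivative $\lambda^u+o(1)$. The deviation from the unstable manifold has logarithmic derivative $-\lambda^s+o(1)$. Here $o(1)$ tends to zero with the size of the neighborhood. Therefore
$$|\log d_n|=(\lambda^u+o(1))\,\tau_n,\qquad|\log d_{n+1}|=(\lambda^s+o(1))\,\tau_n,$$
with the eigenvalues of the saddle that is being passed. It follows that
$$\frac{\tau_{2n+1}}{\tau_{2n}}\to a=\frac{\lambda_+^s}{\lambda_-^u},\qquad\frac{\tau_{2n+2}}{\tau_{2n}}\to\Lambda=\frac{\lambda_+^s\lambda_-^s}{\lambda_+^u\lambda_-^u}>1 .$$
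Summation gives $T_{2n}/\tau_{2n}\to(1+a)/(\Lambda-1)$. This proves (3.1), with $\Lambda_1=1+(\Lambda-1)/(1+a)$. $\square$

### 3.3 The vanishing viscosity limits

Given $1<\Lambda_1<\Lambda$ and $j_-<0<j_+$, define $j(t)=0$ for $t\le0$ and
$$j(t)=\begin{cases}j_+,&\Lambda^n\le t<\Lambda^n\Lambda_1,\\ j_-,&\Lambda^n\Lambda_1\le t<\Lambda^{n+1},\end{cases}\qquad n\in\mathbb Z .$$
For $\theta>0$ put
$$\mathbf u_\theta(x,t)=\Big(-2K\operatorname{sgn}x,\ \ 0,\ \ \operatorname{sgn}(x)\,j\Big(\frac{t-|x|}{\theta}\Big)\Big).\tag{3.3}$$
Then $\mathbf u_\theta=\mathbf u_{\theta'}$ if and only if $\theta/\theta'$ is an integer power of $\Lambda$. So these functions form a circle.

**Theorem 3.3.** *There exist $\Phi\in C^\infty(\mathbb R^3)$, a bounded open convex set $\mathcal O\subset\mathbb R^3$ on which $D^2\Phi$ has three distinct eigenvalues, and constants $K,\Lambda_1,\Lambda,j_\pm$ as above, with the following properties.*

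- *For every $\nu>0$, problem (1.1)–(1.2) with $f=\nabla\Phi$ has a global solution $\mathbf u^\nu$. Its values lie in a compact subset of $\mathcal O$ that is independent of $\nu$.*
- *Every sequence $\nu_n\downarrow0$ has a subsequence along which $\mathbf u^{\nu_n}\to\mathbf u_\theta$ in $L^1_{\rm loc}(\mathbb R\times[0,\infty))$, for some $\theta\in[1,\Lambda)$.*
- *Every $\theta\in[1,\Lambda)$ arises in this way.*

*In particular, $\mathbf u^\nu$ has no limit as $\nu\downarrow0$, even in the sense of distributions.*

Each $\mathbf u_\theta$ consists of a standing shock and infinitely many contact discontinuities with speeds $\pm1$. The characteristic speeds are $-1,1,2K$ on the left of the shock and $-2K,-1,1$ on the right. The shock is thus a Lax shock of the second family.

**Proof.** Define $\Phi$ by (2.1) and (2.8), with $(\alpha,\kappa)$ given by Theorem 3.2. We first consider $\nu=1$.

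*Behavior in the layer.* By Lemma 3.1 and Theorem 2.4, from time $1$ on the solution is shadowed by an orbit on $\mathcal M_\mu$ that starts within $o(1)$ of $(0,P_0,0)$. At this point $S=O(\varepsilon)$. By Corollary 2.5, that orbit is in turn shadowed by an orbit of (2.17) that starts within $O(\varepsilon)<r_0$ of $(0,P_0)$.

The last orbit stays inside $\Gamma$, and both shadowing errors are small for all time. So none of the cut-offs used with Lemma 2.1 is ever active. The solution of (2.10) therefore exists for all $t\ge1$, stays in a fixed ball of $\|\cdot\|_1$, and converges exponentially to the orbit of Theorem 3.2.

The saddles $S_\pm$ are steady states of (2.10), with $R=\pm1+O(\varepsilon)$. Let $J_\pm$ be their fluxes in (2.15). Since $g(\pm1)=\pm(\frac13-\alpha)$ and $\frac13-\alpha\ge\frac1{30}$, we have $J_-<0<J_+$. We put $j_\pm=\rho J_\pm$ and $t_n=1+T_n/\mu$. The times $t_n$ also satisfy (3.1).

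*Behavior outside the layer.* The bound in $\|\cdot\|_1$ gives $|w|\le C_\mu$ on $[-14,14]$. For $t\ge1$ it also gives
$$|u-U|\le\tfrac12e^{-|x|},\qquad|w_1|\le C_\mu e^{-|x|/2}.\tag{3.4}$$
By Lemma 3.1 and the smallness of $\sigma$, formula (2.9) applies for $|x|\ge14$ and all $t\ge0$.

On $x>14$ the function $w_2$ therefore solves $\partial_tw_2+\partial_xw_2=\partial_x^2w_2$, with zero initial data and at most exponential growth. Hence
$$w_2(14+y,t)=\int_0^t\frac{y}{\sqrt{4\pi r^3}}\,e^{-(y-r)^2/4r}\;w_2(14,t-r)\,dr .\tag{3.5}$$
The kernel is a probability density in $r\in(0,\infty)$, with mean $y$ and variance $2y$. The reflected formula holds on $x<-14$.

Thus $|w|\le C_\mu$ and $|u|\le2K+\frac12$ everywhere, and we have found the global bounded solution. The bound $C_\mu$ is independent of $K,\gamma,\rho$. Lemma 2.3 with $R_0=C_\mu+1$ provides the set $\mathcal O=\{(u,\rho w):|u|<2K+1,\ |w|<R_0\}$.

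*The limit.* Let $\nu_n\downarrow0$. By (3.1) we can choose indices $k_n\to\infty$ and pass to a subsequence such that $\nu_nt_{2k_n}\to\theta\in[1,\Lambda]$. For each $l\in\mathbb Z$ we then have
$$\nu_nt_{2(k_n+l)}\to\theta\Lambda^l,\qquad\nu_nt_{2(k_n+l)+1}\to\theta\Lambda^l\Lambda_1 .$$
By the last assertion of Theorem 3.2 and by (2.15),
$$\rho\,w_2(\pm14,t/\nu_n)\to\pm j(t/\theta),$$
locally uniformly for $t>0$ away from the jumps of $j(t/\theta)$.

Now fix $t>0$ and $x\neq0$ such that $j$ is continuous at $(t-|x|)/\theta$. Apply Chebyshev's inequality in (3.5), with $y=|x|/\nu_n-14$. It gives
$$\rho\,w_2(x/\nu_n,t/\nu_n)\to\operatorname{sgn}(x)\,j\big((t-|x|)/\theta\big).$$
The other two components converge by (3.4). So for every $t>0$ we have $\mathbf u^{\nu_n}(x,t)\to\mathbf u_\theta(x,t)$ for almost every $x$. Bounded convergence gives the limit in $L^1_{\rm loc}$. The value $\theta=\Lambda$ gives the same function as $\theta=1$.

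Finally, a prescribed $\theta$ is obtained by taking $\nu_n=\theta/t_{2n}$. $\square$

**Corollary 3.4.** *For the system of Theorem 3.3, the Riemann problem (1.2) has a continuum of vanishing viscosity solutions. All of them satisfy the entropy inequality for $\frac12|\mathbf u|^2$, and none is a function of $x/t$. For every $t>0$, the total variation of $\mathbf u^\nu(\cdot,t)$ tends to infinity as $\nu\downarrow0$.*

**Proof.** The viscous solutions satisfy
$$\big(\tfrac12|\mathbf u|^2\big)_t+\big(\mathbf u\cdot\nabla\Phi-\Phi\big)_x\le\nu\big(\tfrac12|\mathbf u|^2\big)_{xx}.$$
Both the equation and this inequality pass to bounded $L^1_{\rm loc}$ limits. Formula (3.3) shows that $\mathbf u_\theta$ is not self-similar. It also shows that $\mathbf u_\theta(\cdot,t)$ has infinitely many jumps of size $j_+-j_-$. The last claim follows from the convergence at fixed $t$ proved above, and from the lower semicontinuity of the total variation. $\square$

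## 4 Discussion

Theorem 3.3 shows that the smallness assumption in the convergence theorem of Bianchini and Bressan [3] cannot be traded for a convex entropy and uniform boundedness. This is so even for identity viscosity and a single initial jump. The obstruction is not a lack of compactness, since every sequence has a strongly convergent subsequence. Instead, the limit retains the phase of an oscillation in $\log\nu$. The entropy does not prevent this, because the shock dissipates entropy at a fixed rate and can sustain a small oscillation indefinitely.

The example has special features. The two outgoing characteristic fields at the shock share the eigenvector $(0,0,1)$. The Lopatinski determinant therefore vanishes, and the Rankine–Hugoniot conditions leave the emitted amplitude undetermined. This is why the dynamics of the layer is visible in the limit, and why there is no conflict with [23]. Moreover, two parameters were tuned to close the heteroclinic cycle, so we do not claim that non-convergence holds for an open set of fluxes. Strict hyperbolicity is established on a convex set that contains all values of the solutions, rather than on all of $\mathbb R^3$.

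Several questions remain. We use one component as a coordinate and two to carry the oscillator, so the case of $2\times2$ systems is open. Our characteristic fields are not genuinely nonlinear, and the result says nothing about the equations of gas dynamics. Finally, a layer with robustly chaotic slow dynamics might give non-convergence without any tuning of the flux.

## References

1. A. V. Azevedo, D. Marchesin, B. Plohr, K. Zumbrun. Nonuniqueness of solutions of Riemann problems. *Z. Angew. Math. Phys.* 47, 1996.
2. B. Barker, H. Freistühler, K. Zumbrun. Convex entropy, Hopf bifurcation, and viscous and inviscid shock stability. *Arch. Ration. Mech. Anal.* 217, 2015.
3. S. Bianchini, A. Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. *Ann. of Math.* 161, 2005.
4. A. Bressan. One dimensional hyperbolic conservation laws: past and future. *J. Hyperbolic Differ. Equ.*, 2024.
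5. X.-Y. Chen, J. K. Hale, B. Tan. Invariant foliations for $C^1$ semigroups in Banach spaces. *J. Differential Equations* 139, 1997.
6. R. M. Chen, A. Vasseur, C. Yu. Non-uniqueness for continuous solutions to 1D hyperbolic systems. Preprint, 2024.
7. M. Chirilus-Bruckner, P. van Heijster, J. D. M. Rademacher. Chaotic motion and singularity structures of front solutions in multi-component FitzHugh–Nagumo-type systems. arXiv:2406.04458.
8. S.-N. Chow, K. Lu. Invariant manifolds for flows in Banach spaces. *J. Differential Equations* 74, 1988.
9. M. Colombo, G. Crippa, M. Sorella. Anomalous dissipation and lack of selection in the Obukhov–Corrsin theory of scalar turbulence. *Ann. PDE* 9, 2023.
10. C. M. Dafermos. *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed. Springer, 2016.
11. E. N. Dancer, P. Poláčik. Realization of vector fields and dynamics of spatially homogeneous parabolic equations. *Mem. Amer. Math. Soc.* 140(668), 1999.
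12. R. J. DiPerna. Convergence of approximate solutions to conservation laws. *Arch. Ration. Mech. Anal.* 82, 1983.
13. A. Gaunersdorfer. Time averages for heteroclinic attractors. *SIAM J. Appl. Math.* 52, 1992.
14. I. M. Gelfand. Some problems in the theory of quasilinear equations. *Uspekhi Mat. Nauk* 14, 1959.
15. J. Goodman, Z. Xin. Viscous limits for piecewise smooth solutions to systems of conservation laws. *Arch. Ration. Mech. Anal.* 121, 1992.
16. J. Guckenheimer, P. Holmes. *Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields*. Springer, 1983.
17. D. Henry. *Geometric Theory of Semilinear Parabolic Equations*. Lecture Notes in Math. 840, Springer, 1981.
18. O. Jaibi, A. Doelman, M. Chirilus-Bruckner, E. Meron. The existence of localized vegetation patterns in a systematically reduced model for dryland vegetation. arXiv:2001.11804.
19. H. K. Jenssen. Blowup for systems of conservation laws. *SIAM J. Math. Anal.* 31, 2000.
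20. B. L. Keyfitz, H. C. Kranzer. Spaces of weighted measures for conservation laws with singular shock solutions. *J. Differential Equations* 118, 1995.
21. H. A. Kramers. Brownian motion in a field of force and the diffusion model of chemical reactions. *Physica* 7, 1940.
22. S. N. Kruzhkov. First order quasilinear equations in several independent variables. *Mat. Sb.* 81, 1970.
23. F. Rousset. Viscous approximation of strong shocks of systems of conservation laws. *SIAM J. Math. Anal.* 35, 2003.
24. F. Takens. Heteroclinic attractors: time averages and moduli of topological conjugacy. *Bol. Soc. Brasil. Mat.* 25, 1994.
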